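\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\girth}{girth}

\title{Relative spectral gaps and a characterization of Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B85 (primary), 20F65, 46C15 (secondary)}

\begin{document}

\begin{abstract}
We prove that a Banach space $X$ is isomorphic to a Hilbert space if and only if every finitely generated group that embeds coarsely into $\ell_2(X)$ embeds coarsely into Hilbert space. More generally, let $X$ be a rearrangement invariant space, a separable unitary ideal, or an infinite $\ell_r$-sum of copies of any Banach space. Then $X$ coarsely contains a finitely generated group that Hilbert space does not, exactly when $X$ is not linearly isomorphic to a subspace of $L_0$.
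\end{abstract}

\maketitle

\section{Introduction}

Our aim is to decide which Banach spaces coarsely contain more finitely generated groups than Hilbert space does. The question became important with Yu's proof of the Novikov conjecture for groups that embed coarsely into Hilbert space \cite{yu} and its extension to a wider class of Banach spaces \cite{kasparov-yu}.

For spaces of bounded geometry the usual obstruction to an embedding is a spectral gap. Nowak and Sawicki \cite{nowak-sawicki} showed that the gap of an action prevents its warped cone from embedding into Hilbert space, and that the obstruction passes to every $L_p$ with $p<\infty$. The same is true of expanders, of groups containing them \cite{osajda}, and of the relative expanders of Arzhantseva and Tessera \cite{arzhantseva-tessera}. Such examples do not tell us how far from Hilbert space one must go before new groups become embeddable.

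Without bounded geometry the answer is known. Randrianarivony \cite{randrianarivony} proved that a Banach space embeds coarsely into Hilbert space if and only if it is linearly isomorphic to a subspace of $L_0$. This extended the case of $\ell_p$, $p>2$, due to Johnson and Randrianarivony \cite{johnson-randrianarivony}, who pointed out that even there no witness of bounded geometry was available.

We show that the same linear criterion governs finitely generated groups. Theorem~\ref{main} applies to every Banach space containing arbitrarily many well separated copies of each of its finite-dimensional subspaces. If such a space is not a subspace of $L_0$, then it coarsely contains a group that does not embed into Hilbert space. One group can serve countably many spaces at once. In particular, for \emph{every} Banach space $X$ not isomorphic to a Hilbert space there is such a group in $\ell_2(X)$. We do not know whether the assumption about copies can be removed.

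The construction starts from a Poincar\'e inequality comparing long and short vectors of $X$. We arrange that the long vectors generate a well separated subgroup $D$, spread the short vectors over the edges of an expander, and combine the resulting cover with a mod $2$ homology cover. The homology cover separates distant points unless they differ by an element of $D$, and those are separated in $X$. A spectral gap relative to $D$ survives, because squaring a function removes the signs created by the homology cover. Homology covers were introduced into this subject by Arzhantseva, Guentner and \v Spakula \cite{ags}. The closest earlier construction is that of Delabie and Khukhro \cite{delabie-khukhro}, who combined them with expanders. The squaring is related to the tensor square argument of Bekka and Valette \cite{bekka-valette}.

To pass from graphs to groups we prove that a graphical small cancellation group embeds into one of our spaces whenever its relators do (Theorem~\ref{transfer}). For Hilbert space, results of this kind were known for relators with suitable walls \cite{arzhantseva-osajda,osajda} and for relatively hyperbolic groups \cite{dadarlat-guentner}. Our argument uses random trees in place of walls. It also yields a group without property A that embeds bi-Lipschitzly into $L_1$.

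\section{Replicable Banach spaces}

A family of metric spaces embeds \emph{equi-coarsely} into a Banach space if there are maps $f$ on its members satisfying
\[
\rho_-(d(x,y))\le\|f(x)-f(y)\|\le\rho_+(d(x,y))
\]
with common nondecreasing functions $\rho_\pm$ tending to infinity. For a single space this is a \emph{coarse embedding}. For connected graphs we may rescale the maps to be $1$-Lipschitz. By Schoenberg's theorem every $L_1$-space has a map $\phi$ into Hilbert space with $\|\phi(x)-\phi(y)\|^2=\|x-y\|_1$; see \cite{nowak-yu}.

Banach spaces are real. A \emph{subspace of $L_0$} is a Banach space linearly isomorphic to a subspace of the random variables on some probability space, with the topology of convergence in measure.

Call a nonzero Banach space $X$ \emph{replicable} if there is $K\ge1$ with the following property. For every finite-dimensional $E\subseteq X$ and every $L$ there are linear maps $T_1,\dots,T_L\colon E\to X$ with
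\begin{equation}\label{rep}
\max_\alpha\|x_\alpha\|\le\Big\|\sum_\alpha T_\alpha x_\alpha\Big\|\le K\sum_\alpha\|x_\alpha\|\qquad(x_1,\dots,x_L\in E).
\end{equation}
The space $\ell_r(Y)$ is replicable for every $Y\neq0$ and $1\le r<\infty$. So are spaces with a symmetric basis (use disjoint translates), separable unitary ideals (use diagonal blocks), and rearrangement invariant spaces on $[0,1]$ (use independent copies multiplied by independent signs).

\begin{lemma}\label{absorb}
If $X$ is replicable, then so is $X\oplus\ell_2$. A locally finite metric space whose finite subsets embed equi-coarsely into $X\oplus\ell_2$ embeds coarsely into $X$.
\end{lemma}

\begin{proof}
The first claim is immediate. As $X$ is infinite-dimensional, Dvoretzky's theorem and \eqref{rep} with $L=2$ embed all finite-dimensional subspaces of $X\oplus\ell_2$ into $X$ with bounded distortion. By Ostrovskii's theorem \cite{ostrovskii-finite}, a locally finite space embeds coarsely into a Banach space if its finite subsets embed equi-coarsely.
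\end{proof}

\section{Small cancellation groups}

Let $W_1,W_2,\dots$ be connected graphs, possibly infinite, where $W_n$ has finite girth $g_n\ge64$. Suppose their edges are oriented and labelled by a finite set $S$, so that paths without backtracking read reduced words. Such a path is a \emph{piece} if its word is also read along a path that is not its image under a label preserving automorphism of $\bigsqcup W_n$. We call $(W_n)$ a \emph{small cancellation family} if all pieces in $W_n$ are shorter than $g_n/64$.

The group $G$ of the family is generated by $S$, with the words read along closed paths as relations. A \emph{relator} $\Theta$ is the image of a label preserving map from some $W_n$ to the Cayley graph of $G$, and $g_\Theta$ denotes $g_n$. We use three standard facts.
\begin{itemize}
\item[(S1)] These maps are isometric embeddings, and relators are convex \cite[Lemma 2.15]{gruber-sisto}.
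\item[(S2)] A path without backtracking in two different relators $\Theta,\Theta'$ is a piece, so it is shorter than $\min(g_\Theta,g_{\Theta'})/64$.
\item[(S3)] A simple cycle in the Cayley graph either lies in a relator or contains two edge-disjoint shells. A \emph{shell} is a subpath $P$ of a simple cycle $C$ of a relator, with $|P|>\frac{61}{64}|C|$.
\end{itemize}
The last is Greendlinger's lemma \cite[Section V.4]{lyndon-schupp}, applied to the diagrams of \cite[Lemma 2.13]{gruber}, whose interior arcs are pieces.

\begin{theorem}\label{transfer}
Let $G$ be the group of a small cancellation family $(W_n)$.
\begin{enumerate}
\item[(a)] If $(W_n)$ embeds equi-coarsely into a replicable space $X$, then $G$ embeds coarsely into $X$.
\item[(b)] If every $W_n$ embeds into $\ell_1$ with distortion at most $M$, then $G$ embeds into an $L_1$-space with distortion at most $20M$.
\end{enumerate}
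\end{theorem}

Fix a vertex $o$ of the Cayley graph and let $h(x)=d(o,x)$ be the height. Fix a spanning tree whose paths from $o$ are geodesics, and write $x^-$ for the parent of $x$. In each relator choose a vertex $e_\Theta$ of least height, and put $t_\Theta(x)=h(x)-h(e_\Theta)$. Part (a) of the next lemma is a form of the contraction property of relators; compare \cite{acgh}.

\begin{lemma}\label{geometry}
\textup{(a)} If $x\in\Theta$ and $u$ is the first vertex of $\Theta$ on the tree path from $o$ to $x$, then $d(u,e_\Theta)<g_\Theta/64$.

\textup{(b)} Every edge $xy$ outside the tree lies in a relator $\Theta$ with $t_\Theta(x),t_\Theta(y)\ge g_\Theta/4$.
\end{lemma}

\begin{proof}
(a) Assume $u\ne e_\Theta$. Let $\gamma,\gamma'$ be the tree paths to $u$ and $e_\Theta$ from their last common ancestor $o'$. Each meets $\Theta$ only at its endpoint, so together with a geodesic $\beta\subseteq\Theta$ from $u$ to $e_\Theta$ they form a simple cycle. If it lies in a relator, that relator differs from $\Theta$, and (S2) bounds $|\beta|$.

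Otherwise it contains a shell $P\subseteq C\subseteq\Theta'$ for which $o'$ is not an interior vertex. A geodesic subpath of $C$ has length at most $|C|/2$. Hence $P$ is not contained in $\beta$, so $\Theta'\neq\Theta$ and $|P\cap\beta|<|C|/64$. Since $\frac12+\frac1{64}<\frac{61}{64}$, the shell has edges in both $\gamma$ and $\gamma'$. It therefore contains $\beta$, and (S2) applies again.

(b) Let $\gamma,\gamma'$ be the tree paths to $x,y$ from their last common ancestor $o'$. With the edge $xy$ they form a simple cycle. If it lies in a relator $\Theta$, then $|\gamma|,|\gamma'|\ge g_\Theta/2-1$. Otherwise take a shell $P\subseteq C\subseteq\Theta$ as before. Its intersections with $\gamma$ and $\gamma'$ have length at most $|C|/2$ each, hence at least $\frac{29}{64}|C|-1$ each. In both cases $\Theta$ contains the edge $xy$ and the last $g_\Theta/4$ edges of $\gamma$ and $\gamma'$.
\end{proof}

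By (a) and convexity, the tree path to a vertex $x\in\Theta$ lies in $\Theta$ at all heights from $h(e_\Theta)+g_\Theta/64$ on, and
\begin{equation}\label{depth}
d(x,e_\Theta)\le t_\Theta(x)+g_\Theta/64.
\end{equation}
Call $x$ \emph{deep in} $\Theta$ if $x\in\Theta$ and $t_\Theta(x)\ge g_\Theta/32$. The tree path to $x$ then ends with more than $g_\Theta/64$ edges of $\Theta$. By (S2), a vertex is deep in at most one relator.

\begin{proof}[Proof of Theorem~\ref{transfer}]
Transport the given embeddings to $1$-Lipschitz maps $f_\Theta\colon\Theta\to X$, where $X=\ell_1$ in case (b).

Choose independent random numbers $s_\Theta$, uniform in $[g_\Theta/8,g_\Theta/4]$. We define a \emph{step} from each vertex $v\ne o$. If $v\in\Theta$ and $t_\Theta(v)\ge s_\Theta$ for some relator, necessarily unique, then $v$ \emph{jumps} to $e_\Theta$, and the step has name $\Theta$. Otherwise $v$ moves to $v^-$, and the step has name $v$. The length of a step is the distance between its ends. Steps lower the height, so they form a chain from any $x$ to $o$. No name occurs twice in a chain.

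Let $U_s(x)\in\ell_1$ be the vector, indexed by names, that records the lengths of the steps in the chain of $x$. Let $V_s(x)\in\ell_1(X)$, indexed by relators, have coordinate $f_\Theta(v)-f_\Theta(e_\Theta)$ if the chain jumps from $v$ in $\Theta$, and $0$ otherwise. Put $F_s=(U_s,V_s)$, with the sum of the two norms. For fixed $x$ it takes finitely many values.

\emph{Upper bound.} We prove by induction on the larger height that
\begin{equation}\label{stretch}
\EE\|F_s(x)-F_s(y)\|\le20\qquad\text{for every edge }xy.
\end{equation}
If the edge is outside the tree, then both ends jump in the same relator by Lemma~\ref{geometry}(b), and the norm is at most $2$.

Let $y=x^-$. The norm is $1$ if $x$ does not jump. Suppose $x$ is deep in $\Theta$, and drop the subscripts from $g_\Theta,t_\Theta,e_\Theta$. If both $x$ and $y$ jump in $\Theta$, the norm is at most $2$. There remains the event $t(y)<s_\Theta\le t(x)$. It has probability at most $8/g$, and is empty unless $g/8\le t(x)<g/4+1$.

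Let $z$ be the ancestor of $y$ with $t(z)=\lceil g/32\rceil$. The vertices of the tree path from $z$ to $y$ are deep in $\Theta$, so on this event none of them jumps. Using \eqref{depth},
\[
\|F_s(y)-F_s(z)\|+\|F_s(x)-F_s(e)\|\le d(y,z)+2d(x,e)\le g.
\]
Moreover $d(z,e)\le g/16$, so a geodesic from $e$ to $z$ stays below height $h(x)$. By induction $\EE\|F_s(z)-F_s(e)\|\le20g/16$. This last random variable is independent of $s_\Theta$, because $t(z)<g/8$. The expectation in \eqref{stretch} is thus at most $2+\frac8g(g+\frac{20g}{16})=20$.

\emph{Lower bound.} Fix $x,y$ and put $N_s=\|U_s(x)-U_s(y)\|$. Follow the two chains until they merge. If two of these steps have the same name, then they are jumps in one relator $\Theta$, and they are the last steps before the merger. We then say that the chains \emph{meet in} $\Theta$, and denote by $v_s,w_s$ the vertices from which they jump. Every other step before the merger contributes its full length to $N_s$. Hence either
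\begin{equation}\label{cases}
d(x,y)\le N_s,\quad\text{or the chains meet in a relator and }\ d(x,v_s)+d(y,w_s)\le N_s.
\end{equation}
In case (b) this gives $\|F_s(x)-F_s(y)\|\ge d(x,y)/M$ for every $s$. By \eqref{stretch}, $x\mapsto(s\mapsto F_s(x))$ is the required embedding.

For (a), put $V=\EE V_s$. Suppose that $\EE N_s\le C$ and that every coordinate of $V(x)-V(y)$ has norm at most $C$. We claim that $d(x,y)$ is bounded in terms of $C$, and may assume $d(x,y)>2C$.

With probability at least $1/2$ we have $N_s\le2C$. The chains then meet in a relator, which is determined by a vertex $v_s$ of the ball $B(x,2C)$. Let $b$ be the cardinality of this ball. There is therefore a relator $\Theta$ for which the event $\mathcal S$ that the chains meet in $\Theta$ has probability at least $1/(2b)$ and contains an outcome with $N_s\le2C$. Let $v,w$ be the vertices $v_s,w_s$ of that outcome.

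On $\mathcal S$, the $\Theta$-coordinate of $V_s(x)-V_s(y)$ is $f_\Theta(v_s)-f_\Theta(w_s)$. By \eqref{cases} this is within $N_s+2C$ of $f_\Theta(v)-f_\Theta(w)$. Outside $\mathcal S$ the coordinate has norm at most $N_s$. Taking expectations gives
\[
\PP(\mathcal S)\,\|f_\Theta(v)-f_\Theta(w)\|\le4C.
\]
So $\|f_\Theta(v)-f_\Theta(w)\|\le8Cb$. This bounds $d(v,w)$, and hence $d(x,y)$.

Finally, regard $U(x)=(s\mapsto U_s(x))$ as an element of an $L_1$-space. On a finite subset of $G$, the map $V$ has finitely many nonzero coordinates, all with values in one finite-dimensional subspace of $X$. Choose maps $T_\Theta$ as in \eqref{rep} and send $x$ to
\[
\Big(\sum_\Theta T_\Theta V(x)_\Theta,\ \phi(U(x))\Big)\in X\oplus\ell_2.
\]
By \eqref{stretch} and the claim, these maps embed the finite subsets of $G$ equi-coarsely. Lemma~\ref{absorb} completes the proof.
\end{proof}

\section{Main result}

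\begin{theorem}\label{main}
Let $X_1,X_2,\dots$ be replicable Banach spaces, none of which is a subspace of $L_0$. There is a finitely generated group that embeds coarsely into every $X_m$ but not into Hilbert space.

Consequently, for a replicable space $X$ the following are equivalent:
\begin{enumerate}
\item every finitely generated group that embeds coarsely into $X$ embeds coarsely into Hilbert space;
\item the same holds for every metric space of bounded geometry;
\item $X$ is a subspace of $L_0$.
\end{enumerate}
\end{theorem}

By \cite{randrianarivony}, condition (3) holds if and only if $X$ embeds coarsely into Hilbert space. So the equivalence follows from the first assertion, which occupies the rest of this section. Let $K_m$ be the constant in \eqref{rep} for $X_m$.

\subsection*{Inequalities for characters}

All abelian groups below carry the discrete topology. For a finitely supported probability measure $\mu$ and a character $\chi$ put
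\[
\cE_\mu(\chi)=\int|1-\chi|^2\,d\mu.
\]
Symmetrizing $\mu$ does not change this quantity, and for symmetric $\mu$ it equals $2(1-\hat\mu(\chi))$. The next lemma is a translation invariant version of the duality of Ostrovskii and Tessera \cite{ostrovskii-survey,tessera}.

\begin{lemma}\label{duality}
Suppose a Banach space $X$ does not embed coarsely into Hilbert space. Then there is $C$ such that for every $R>1$ there are finitely supported probability measures $\mu$ on $\{\|x\|\le1\}$ and $\nu$ on $\{\|x\|\ge R\}$ with $\cE_\nu\le C\cE_\mu$.
\end{lemma}

\begin{proof}
Suppose that for each $C$ the conclusion fails for some $R=R(C)$. Let $\mathcal K$ be the convex cone generated by the functions $|1-\chi|^2$. Take nonempty finite sets $U\subseteq\{\|x\|\le1\}$ and $V\subseteq\{\|x\|\ge R\}$.

Some $\psi\in\mathcal K$ satisfies $\psi<1$ on $U$ and $\psi>C$ on $V$. Otherwise separation in $\mathbb R^{U\cup V}$ gives numbers $a_u,b_v\ge0$, not all zero, with
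\[
\sum a_u\le C\sum b_v,\qquad\sum b_v\psi(v)\le\sum a_u\psi(u)\quad(\psi\in\mathcal K).
\]
Then $\sum b_v>0$, and $\sum a_u>0$ because characters separate points. Normalizing gives a pair $\mu,\nu$ that was excluded.

Since $\sqrt\psi$ is subadditive, $\psi(x)\le\lceil\|x\|\rceil^2$ once $U$ contains $x/\lceil\|x\|\rceil$. A pointwise limit as $U,V$ increase is a conditionally negative definite function $\psi_C\le\lceil\|\cdot\|\rceil^2$ with $\psi_C(x)\ge C$ for $\|x\|\ge R(C)$. By Schoenberg's theorem $\sum_k2^{-k}\psi_{4^k}$ defines a coarse embedding of $X$ into Hilbert space, a contradiction.
\end{proof}

We next make the long vectors generate a separated subgroup.

\begin{lemma}\label{lattice}
For every $n$ there are a finitely generated abelian group $A$, a finitely supported probability measure $\mu$ whose support generates $A$, a basis $w_1,\dots,w_N$ of a nonzero free abelian subgroup $D\le A$, and homomorphisms $\Phi_m\colon A\to X_m\oplus_1\ell_1$ for $m\le n$, such that
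\begin{enumerate}
\item[(a)] $\frac1N\sum_i|1-\xi(w_i)|^2\le96\,\cE_\mu(\xi)$ for every character $\xi$ of $A$;
\item[(b)] $\|\Phi_m(u)\|\le K_m$ for $u\in\supp\mu$;
\item[(c)] $\|\Phi_m(\tau)\|\ge n$ for all nonzero $\tau\in D$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\le n$ let $C_m$ be given by Lemma~\ref{duality} for $X_m$, and fix an integer $k\ge2C_m$. Take symmetric measures $\mu_m,\nu_m$ for $R=kn$. Replace $\mu_m$ by $(\frac12\delta_0+\frac12\mu_m)^{*k}$, and then dilate both measures by $1/k$. Now $\mu_m$ is supported in the unit ball, $\nu_m$ is supported in $\{\|x\|\ge n\}$, and
\[
0\le\hat\mu_m\le\exp(-(1-\hat\nu_m)).
\]
Let $\mu_0,\nu_0$ be the product measures on $X_1\times\dots\times X_n$. At any character, with $\sigma=\sum_m(1-\hat\nu_m)$,
\[
1-\hat\nu_0\le\min(2,\sigma)\le4(1-e^{-\sigma})\le4(1-\hat\mu_0).
\]
Choose a list $v_1,\dots,v_J$, with repetitions, whose uniform distribution is at most $2\nu_0$. Then
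\begin{equation}\label{block}
\frac1J\sum_j|1-\chi(v_j)|^2\le8\,\cE_{\mu_0}(\chi).
\end{equation}
Let $\Lambda$ be the group generated by $\supp\mu_0$. Every character trivial on $\Lambda$ is trivial on the $v_j$, so $v_j\in\Lambda$. Characters of $\Lambda$ extend to the product, so they satisfy \eqref{block}.

Take a finite simple graph of girth greater than $n$, with edges coloured by $1,\dots,J$ so that every vertex sees each colour exactly once. The Cayley graph of a suitable finite quotient of the free product of $J$ copies of $\ZZ/2$ will do. Let $I$ be its vertex set and number its edges $1,\dots,N$. Put $A=\Lambda^I\oplus\ZZ^N$. Write $x^{(\alpha)}$ for the copy of $x\in\Lambda$ at $\alpha\in I$, and $\epsilon_i$ for the basis of $\ZZ^N$.

Let $\mu$ be the average of two measures: the law of $u^{(\alpha)}$, with $u\sim\mu_0$ and $\alpha$ uniform, and the uniform measure on the $\epsilon_i$. If the edge $i$ has colour $j$ and joins $\alpha$ to $\beta$, set
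\[
w_i=v_j^{(\alpha)}+v_j^{(\beta)}+\epsilon_i.
\]
These elements are independent. Each pair (vertex, colour) occurs once among them, so \eqref{block} and $(r+s+t)^2\le3(r^2+s^2+t^2)$ give (a).

Apply \eqref{rep} in $X_m$ to the span of the $m$-th coordinates of $\Lambda$, with copies indexed by $I$. Define
\[
\Phi_m\big((x_\alpha)_\alpha,z\big)=\Big(\sum_\alpha T_\alpha x_{\alpha,m},\ z\Big).
\]
Then (b) holds. Let $\tau=\sum z_iw_i\neq0$. If $\|z\|_1\ge n$, then (c) is clear. Otherwise the edges with $z_i\ne0$ form a forest. At a leaf $\alpha$ the component of $\tau$ is a nonzero integer multiple of some $v_j$, and (c) follows from the left side of \eqref{rep}.
\end{proof}

\subsection*{Covers with a relative spectral gap}

The matrices
\[
a=\begin{pmatrix}1&4\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\4&1\end{pmatrix},\qquad c=\begin{pmatrix}5&2\\2&1\end{pmatrix}
\]
are a free basis of the words of even length in Sanov's free subgroup of $\operatorname{SL}_2(\ZZ)$. For a large prime $p$, let $B_p$ be the Cayley graph of $Q=\operatorname{SL}_2(\FF_p)$ with respect to $a,b,c$. Bourgain and Gamburd \cite{bourgain-gamburd} proved that the generators of a non-elementary subgroup of $\operatorname{SL}_2(\ZZ)$ give expanders modulo primes. Applied to $a,b$ alone, this provides $\kappa>0$, independent of $p$, with
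\begin{equation}\label{gap}
\kappa\sum_{q\in Q}\|\psi_q-\bar\psi\|^2\le\sum_{q\in Q}\big(\|\psi_{qa}-\psi_q\|^2+\|\psi_{qb}-\psi_q\|^2\big)
\end{equation}
for every Hilbert space valued function $\psi$ on $Q$ with mean $\bar\psi$. In particular $B_p$ has diameter $O(\log p)$. Its girth is at least a constant times $\log p$, by Margulis's argument \cite{margulis}.

\begin{proposition}\label{covers}
There is an absolute constant $C_1$ with the following property. For every $n$ and every sufficiently large prime $p$ there is a connected normal cover $W\to B_p$, of finite girth, such that
\begin{enumerate}
\item[(a)] $W$ embeds coarsely into Hilbert space;
\item[(b)] for each $m\le n$ there is a $(K_m+1)$-Lipschitz map $f\colon W\to X_m\oplus_1\ell_1$ such that, for $t<\min(\girth B_p,\,n/(K_m+1))$,
\[
\|f(x)-f(y)\|\le t\quad\text{implies}\quad d(x,y)\le t;
\]
\item[(c)] every $1$-Lipschitz map from $W$ to Hilbert space sends some two vertices at distance at least $n/K_1$ to points at distance at most $C_1$.
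\end{enumerate}
\end{proposition}

\begin{proof}
Take the data of Lemma~\ref{lattice}. For large $p$ there is a function $\eta\colon Q\to\supp\mu$ that takes each value $u$ at least $\mu(u)|Q|/2$ times. Let $Z_1$ be the graph on $Q\times A$ in which $(q,z)$ is joined to
\[
(qa,z),\qquad(qb,z),\qquad(qc,z+\eta(q)).
\]
It is connected, since $a,b$ generate $Q$ and $\supp\mu$ generates $A$. It covers $B_p$ with deck group $A$. Put $Z_0=Z_1/D$, and let $W$ be the cover of $Z_0$ corresponding to the kernel of
\[
\pi_1(Z_0)\longrightarrow H_1(Z_0;\FF_2)\times D.
\]
The image $\Delta$ of this homomorphism is the deck group of $W\to Z_0$. It is abelian and projects onto $D$. Since $2(\beta,\tau)=(0,2\tau)$, it contains $\{0\}\times2D$.

The group $\pi_1(W)$ is the intersection of $\pi_1(Z_1)$ with a characteristic subgroup of $\pi_1(Z_0)$. Both $\pi_1(Z_1)$ and $\pi_1(Z_0)$ are normal in $\pi_1(B_p)$, so $W\to B_p$ is normal. Its deck group is an extension of $A/D$ by $\Delta$, hence amenable. Thus $W$ is not a tree, has F\o lner sets, and satisfies (a); see \cite{nowak-yu}.

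\emph{Proof of} (b). A vertex $x\in W$ has an $A$-coordinate $z(x)$, read in $Z_1$. It also determines the set $\omega(x)$ of edges of $Z_0$ traversed an odd number of times by the projection of any path from a base vertex to $x$. Put
\[
f(x)=\big(\Phi_m(z(x)),\mathbf 1_{\omega(x)}\big).
\]
This map is $(K_m+1)$-Lipschitz.

Suppose $\|f(x)-f(y)\|\le t$, with $t$ as in (b). The symmetric difference of $\omega(x)$ and $\omega(y)$ has fewer edges than the girth of $Z_0$, so it contains no cycle. It is therefore a path, possibly trivial, between the images of $x$ and $y$. Its lift from $x$ ends at a vertex $y'$ with $d(x,y')\le t$ and $\omega(y')=\omega(y)$. Hence $y=(0,\tau)y'$ for some $\tau\in D$, and
\[
\|\Phi_m(\tau)\|\le t+K_mt<n.
\]
Lemma~\ref{lattice}(c) gives $\tau=0$, so $y=y'$.

\emph{Proof of} (c). Let $\tau_i=(0,2w_i)\in\Delta$. By Lemma~\ref{lattice}(b),(c), each $\tau_i$ moves every vertex by at least $n/K_1$. We first show that for finitely supported $f\colon W\to\mathbb C$,
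\begin{equation}\label{relative}
\frac1N\sum_i\|f\circ\tau_i-f\|_2^2\le C_2\|\nabla f\|_2^2.
\end{equation}
Here $\|\nabla f\|_2^2$ is the sum of $|f(x)-f(y)|^2$ over all edges, and $C_2$ is an absolute constant.

For a character $\chi$ of $\Delta$ put $f_\chi(x)=\sum_{\delta\in\Delta}\overline{\chi(\delta)}f(\delta x)$, so that $f_\chi(\delta x)=\chi(\delta)f_\chi(x)$. The moduli of $f_\chi$ and of its differences along edges descend to $Z_0$, and we compute their norms there. Define a character of $D$ by $\theta(\tau)=\chi(0,2\tau)$, and put
\[
\lambda=\frac1N\sum_i|1-\theta(w_i)|^2\le4.
\]
Since $\chi(\tau_i)=\theta(w_i)$, Plancherel's formula reduces \eqref{relative} to
\begin{equation}\label{fibre}
\lambda\|f_\chi\|^2\le C_2\|\nabla f_\chi\|^2.
\end{equation}

The map $\zeta\mapsto\zeta^2/|\zeta|$, extended by $0$ at the origin, preserves moduli and is $2$-Lipschitz on $\mathbb C$. So $\psi=f_\chi^2/|f_\chi|$ satisfies
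\[
\|\psi\|=\|f_\chi\|,\qquad\|\nabla\psi\|\le2\|\nabla f_\chi\|.
\]
As $\chi(\beta,\tau)^2=\theta(\tau)$, the function $\psi$ descends to $Z_1$, and $\psi(q,z+\tau)=\theta(\tau)\psi(q,z)$ for $\tau\in D$.

Let $\mathcal H$ be the Hilbert space of functions on $A$ that transform by $\theta$ under $D$ and are square summable over $A/D$. Let $\pi$ be the representation of $A$ on $\mathcal H$ by translations. Regard $\psi$ as a map $q\mapsto\psi_q\in\mathcal H$, with mean $\bar\psi$. By \eqref{gap},
\[
\sum_q\|\psi_q-\bar\psi\|^2\le\kappa^{-1}\|\nabla\psi\|^2.
\]
The $c$-edges contribute $\sum_q\|\pi(\eta(q))\psi_{qc}-\psi_q\|^2$ to $\|\nabla\psi\|^2$. Therefore
\[
\sum_q\|\pi(\eta(q))\bar\psi-\bar\psi\|^2\le3(1+2\kappa^{-1})\|\nabla\psi\|^2.
\]
By the choice of $\eta$, the spectral theorem and Lemma~\ref{lattice}(a), the left side is at least
\[
\frac{|Q|}2\int\|\pi(u)\bar\psi-\bar\psi\|^2\,d\mu(u)\ge\frac{|Q|}{192N}\sum_i\|\pi(w_i)\bar\psi-\bar\psi\|^2=\frac{\lambda|Q|}{192}\|\bar\psi\|^2.
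\]
Since $\|\psi\|^2=|Q|\|\bar\psi\|^2+\sum_q\|\psi_q-\bar\psi\|^2$, we obtain \eqref{fibre}, and so \eqref{relative}. Summing over coordinates extends \eqref{relative} to Hilbert space valued functions.

Now let $F$ be a $1$-Lipschitz map from $W$ to Hilbert space, and let
\[
\rho=\inf_{i,x}\|F(\tau_ix)-F(x)\|.
\]
Put $r=1/(12C_2)$. Schoenberg's theorem gives unit vectors $\xi_x$ with $\|\xi_x-\xi_y\|^2=2-2\exp(-r\|F(x)-F(y)\|^2)$. Apply \eqref{relative} to $\mathbf 1_\Omega\,\xi$ for a finite set $\Omega$ with edge boundary $\partial\Omega$. The graph is $6$-regular, so
\[
\min\big(1,2-2e^{-r\rho^2}\big)\,|\Omega|\le C_2\big(6r|\Omega|+|\partial\Omega|\big).
\]
Along F\o lner sets this gives $2-2e^{-r\rho^2}\le\frac12$. Thus $\rho$ is bounded by an absolute constant.
\end{proof}

\subsection*{The group}

We use Osajda's labelling theorem \cite[Theorem 2.7]{osajda}. Consider finite connected graphs of bounded degree, with diameter at most a constant times the girth, and with $\lfloor\girth/64\rfloor$ greater than $1$ and strictly increasing. Such graphs have a reduced labelling by a finite set in which no path without backtracking, of length at least $1/64$ of the girth of its graph, has the same label as another path.

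\begin{proof}[Proof of Theorem~\ref{main}]
Choose rapidly increasing primes $p_n$, and let $W_n\to B_{p_n}$ be given by Proposition~\ref{covers}. Label the graphs $B_{p_n}$ by Osajda's theorem and, as in \cite{osajda}, lift the labels to the covers.

Suppose a path in $W_n$ without backtracking, of length at least $\girth(B_{p_n})/64$, has the same label as another path. Their projections coincide. Since the cover is normal, the two paths differ by a deck transformation. As $\girth W_n\ge\girth B_{p_n}$, the graphs $W_n$ form a small cancellation family. Let $G$ be its group.

By (S1), $G$ contains every $W_n$ isometrically. A coarse embedding of $G$ is Lipschitz, so Proposition~\ref{covers}(c) shows that $G$ does not embed coarsely into Hilbert space.

Fix $m$. Map $W_n$ to $X_m\oplus\ell_2$ by the direct sum of two maps. The first is a $1$-Lipschitz coarse embedding from Proposition~\ref{covers}(a). The second, used when $n\ge m$, is the map from (b), with its $\ell_1$-coordinate composed with $\phi$. The Lipschitz constants are bounded independently of $n$.

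Suppose the images of $x,y\in W_n$ are within distance $t$. For all but finitely many $n$, depending on $t$, part (b) gives $d(x,y)\le t+t^2$. For the remaining $n$, part (a) bounds $d(x,y)$. Hence $(W_n)$ embeds equi-coarsely into the replicable space $X_m\oplus\ell_2$. Theorem~\ref{transfer} and Lemma~\ref{absorb} embed $G$ coarsely into $X_m$.
\end{proof}

\section{Examples}

\subsection*{Groups that detect non-Hilbertian spaces}

\begin{corollary}\label{hilbert}
A Banach space $X$ is isomorphic to a Hilbert space if and only if every finitely generated group that embeds coarsely into $\ell_2(X)$ embeds coarsely into Hilbert space.
\end{corollary}

\begin{proof}
By Theorem~\ref{main} it suffices to show that $\ell_2(X)$ is not a subspace of $L_0$ when $X$ is not Hilbertian. Results of this type go back to Kalton \cite{kalton}; we include an argument.

Fix $\varepsilon>0$. By the criterion of Lindenstrauss and Pe\l czy\'nski \cite[Theorem 7.3]{lindenstrauss-pelczynski}, there are finite lists of nonzero vectors in $X$ with
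\[
\sum\theta(v_j)^2\le\sum\theta(u_i)^2\quad(\theta\in X^*),\qquad\sum\|u_i\|^2\le\varepsilon^2\sum\|v_j\|^2.
\]
Let $u=\pm\varepsilon u_i/\|u_i\|$ and $v=\pm v_j/\|v_j\|$, with random signs and with indices chosen with probabilities proportional to $\|u_i\|^2$ and $\|v_j\|^2$. Then $\EE\theta(v)^2\le\EE\theta(u)^2$.

Choose $L$ so that each value of $u$ has probability at least $1/L$. Let $x\in\ell_2(X)$ have as its first $L$ coordinates independent copies of $u/\sqrt L$, and zeros elsewhere. Let $y$ be $v$ placed in one of these coordinates at random. Then $\|x\|=\varepsilon$ and $\|y\|=1$.

Independent symmetric real random variables satisfy
\[
\EE\min\Big(1,\Big(\sum\zeta_\alpha\Big)^2\Big)\gtrsim\EE\min\Big(1,\sum\zeta_\alpha^2\Big)\gtrsim\min\Big(1,\sum\EE\min(1,\zeta_\alpha^2)\Big)
\]
with absolute constants. The first inequality is the Paley--Zygmund inequality for random signs, and the second follows on comparing $\min(1,s)$ with $1-e^{-s}$. By the choice of $L$ we have $\EE\min(L,\theta(u)^2)\ge\min(1,\EE\theta(u)^2)$. So for any functional $\theta=(\theta_\alpha)$ on $X^L$,
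\[
\EE\min(1,\theta(y)^2)\le\frac1L\sum_\alpha\min(1,\EE\theta_\alpha(u)^2)\lesssim\EE\min(1,\theta(x)^2).
\]

Suppose $T\colon\ell_2(X)\to L_0$ is an isomorphic embedding, and put $\psi(z)=\int\min(1,|Tz|^2)$. On a finite-dimensional subspace $T$ is a random linear functional, so $\EE\psi(y)\lesssim\EE\psi(x)$. The left side is bounded away from $0$, while the right side tends to $0$ with $\varepsilon$. This is a contradiction.
\end{proof}

For instance, $\ell_2(\ell_p)$ with $1\le p<2$ is a Banach lattice of cotype $2$ that coarsely contains a group not embeddable into Hilbert space.

\subsection*{Groups in classical Banach spaces}

Kalton \cite{kalton} proved that $\ell_1(X)$ is a subspace of $L_0$ if and only if $X$ is isomorphic to a subspace of an $L_1$-space. Theorem~\ref{main} therefore gives the following.

\begin{corollary}
A Banach space $X$ is isomorphic to a subspace of an $L_1$-space if and only if every finitely generated group that embeds coarsely into $\ell_1(X)$ embeds coarsely into Hilbert space.
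\end{corollary}

The trace class and the Lipschitz-free space over the plane are isomorphic to their $\ell_1$-sums (for the latter see \cite{kaufmann}). Neither embeds linearly into $L_1$ \cite{pisier,naor-schechtman}. The spaces $\ell_{2+1/m}$ are not subspaces of $L_0$ \cite{johnson-randrianarivony}. Moreover $L_p$ embeds coarsely into $L_q$ for $p<q$ \cite{mendel-naor}, and a group that embeds coarsely into $L_q$ embeds into $\ell_q$ by \cite{ostrovskii-finite}. We can apply Theorem~\ref{main} to all these spaces together.

\begin{corollary}
There is a finitely generated group that does not embed coarsely into Hilbert space, but embeds coarsely into $\ell_2(\ell_1)$, into the trace class, into the Lipschitz-free space over the plane, and into $\ell_q$ for every $q>2$.
\end{corollary}

\subsection*{A group in $\boldsymbol{L_1}$ without property A}

Guentner and Kaminker \cite{guentner-kaminker} showed that a finitely generated group with Hilbert compression exponent greater than $1/2$ has property A. Theorem~\ref{transfer}(b) shows that this threshold is optimal.

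\begin{corollary}
There is a finitely generated group without property A that embeds bi-Lipschitzly into an $L_1$-space. Its Hilbert compression exponent is $1/2$.
\end{corollary}

\begin{proof}
Let $W_n$ be the mod $2$ homology cover of $B_{p_n}$, labelled as in the proof of Theorem~\ref{main}. Define $\omega$ as in Proposition~\ref{covers}, using the edges of $B_{p_n}$. Following \cite{ostrovskii-girth}, we check that the maps $x\mapsto\mathbf 1_{\omega(x)}$ have bounded distortion.

If $\omega(x)$ and $\omega(y)$ differ in $k$ edges, these edges split into a path between the images of $x,y$ and at most $k/\girth B_{p_n}$ cycles. Visit each cycle along a geodesic traversed twice. This gives
\[
k\le d(x,y)\le k\big(1+2\operatorname{diam}B_{p_n}/\girth B_{p_n}\big).
\]
By Theorem~\ref{transfer}(b), the group of the family embeds bi-Lipschitzly into an $L_1$-space. Composing with $\phi$ gives compression at least $1/2$. The group contains finite $6$-regular graphs of growing girth isometrically, so it fails property A by Willett's theorem \cite{willett}.
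\end{proof}

\begin{thebibliography}{99}

\bibitem{acgh} G. Arzhantseva, C. Cashen, D. Gruber and D. Hume, \emph{Negative curvature in graphical small cancellation groups}, Groups Geom. Dyn. 13 (2019).

\bibitem{ags} G. Arzhantseva, E. Guentner and J. \v Spakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. 22 (2012).

\bibitem{arzhantseva-osajda} G. Arzhantseva and D. Osajda, \emph{Graphical small cancellation groups with the Haagerup property}, preprint (2014).

\bibitem{arzhantseva-tessera} G. Arzhantseva and R. Tessera, \emph{Relative expanders}, Geom. Funct. Anal. 25 (2015).

\bibitem{bekka-valette} B. Bekka and A. Valette, \emph{Kazhdan's property (T) and amenable representations}, Math. Z. 212 (1993).

\bibitem{bourgain-gamburd} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\operatorname{SL}_2(\FF_p)$}, Ann. of Math. 167 (2008).

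\bibitem{dadarlat-guentner} M. Dadarlat and E. Guentner, \emph{Uniform embeddability of relatively hyperbolic groups}, J. Reine Angew. Math. 612 (2007).

\bibitem{delabie-khukhro} T. Delabie and A. Khukhro, \emph{Box spaces of the free group that neither contain expanders nor embed into a Hilbert space}, Adv. Math. 336 (2018).

\bibitem{gruber} D. Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{gruber-sisto} D. Gruber and A. Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier 68 (2018).

\bibitem{guentner-kaminker} E. Guentner and J. Kaminker, \emph{Exactness and uniform embeddability of discrete groups}, J. London Math. Soc. 70 (2004).

\bibitem{johnson-randrianarivony} W. B. Johnson and N. L. Randrianarivony, \emph{$\ell_p$ $(p>2)$ does not coarsely embed into a Hilbert space}, Proc. Amer. Math. Soc. 134 (2006).

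\bibitem{kalton} N. J. Kalton, \emph{Banach spaces embedding into $L_0$}, Israel J. Math. 52 (1985).

\bibitem{kasparov-yu} G. Kasparov and G. Yu, \emph{The Novikov conjecture and geometry of Banach spaces}, Geom. Topol. 16 (2012).

\bibitem{kaufmann} P. L. Kaufmann, \emph{Products of Lipschitz-free spaces and applications}, Studia Math. 226 (2015).

\bibitem{lindenstrauss-pelczynski} J. Lindenstrauss and A. Pe\l czy\'nski, \emph{Absolutely summing operators in $\mathcal L_p$-spaces and their applications}, Studia Math. 29 (1968).

\bibitem{lyndon-schupp} R. Lyndon and P. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{margulis} G. A. Margulis, \emph{Explicit constructions of graphs without short cycles and low density codes}, Combinatorica 2 (1982).

\bibitem{mendel-naor} M. Mendel and A. Naor, \emph{Euclidean quotients of finite metric spaces}, Adv. Math. 189 (2004).

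\bibitem{naor-schechtman} A. Naor and G. Schechtman, \emph{Planar earthmover is not in $L_1$}, SIAM J. Comput. 37 (2007).

\bibitem{nowak-sawicki} P. W. Nowak and D. Sawicki, \emph{Warped cones and spectral gaps}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{nowak-yu} P. W. Nowak and G. Yu, \emph{Large scale geometry}, European Mathematical Society, 2012.

\bibitem{osajda} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. 225 (2020).

\bibitem{ostrovskii-survey} M. I. Ostrovskii, \emph{Coarse embeddability into Banach spaces}, Topology Proc. 33 (2009).

\bibitem{ostrovskii-finite} M. I. Ostrovskii, \emph{Embeddability of locally finite metric spaces into Banach spaces is finitely determined}, Proc. Amer. Math. Soc. 140 (2012).

\bibitem{ostrovskii-girth} M. I. Ostrovskii, \emph{Low-distortion embeddings of graphs with large girth}, J. Funct. Anal. 262 (2012).

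\bibitem{pisier} G. Pisier, \emph{Some results on Banach spaces without local unconditional structure}, Compositio Math. 37 (1978).

\bibitem{randrianarivony} N. L. Randrianarivony, \emph{Characterization of quasi-Banach spaces which coarsely embed into a Hilbert space}, Proc. Amer. Math. Soc. 134 (2006).

\bibitem{tessera} R. Tessera, \emph{Coarse embeddings into a Hilbert space, Haagerup property and Poincar\'e inequalities}, J. Topol. Anal. 1 (2009).

\bibitem{willett} R. Willett, \emph{Property A and graphs with large girth}, J. Topol. Anal. 3 (2011).

\bibitem{yu} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000).

\end{thebibliography}

\end{document}
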